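# Approximation resistance is undecidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** Unless P = NP, no algorithm decides from the truth table of a Boolean predicate whether it is approximation resistant. This answers a question of Austrin and Khot and of Khot, Tulsiani and Worah. The same holds for strong resistance, for resistance on partite instances, and for resistance on satisfiable instances. The vanishing-measure criterion of Khot, Tulsiani and Worah is undecidable with no complexity assumption. The proof does not use Unique Games. It takes the moment-function method that Brakensiek, Huang, Potechin and Zwick used to analyze MAX NAE-SAT and uses it to design predicates.

## 1. Introduction

Let $P:\{\pm1\}^k\to\{0,1\}$ be a nonconstant predicate, and let $\rho$ be the fraction of inputs it accepts. An instance of MAX CSP$(P)$ is a rational probability distribution over constraints. Each constraint applies $P$ to literals of $k$ distinct variables. The *value* of an assignment is the probability that it satisfies a constraint, so a random assignment has expected value $\rho$.

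Consider the problem of distinguishing optimum at least $1-\varepsilon$ from optimum at most $\rho+\varepsilon$. The predicate is **approximation resistant** if this is NP-hard for every small $\varepsilon>0$. It is **approximable** if this takes polynomial time for some small $\varepsilon>0$.

Three stronger forms of resistance are standard:

- *Strong* resistance requires every assignment to a NO instance to have value within $\varepsilon$ of $\rho$.
- *Partite* resistance requires the $k$ argument positions to use disjoint sets of variables.
- Resistance *on satisfiable instances* requires YES instances to have optimum 1.

We treat them together. Call $P$ **$\tau$-hard** if there is a polynomial-time reduction from 3SAT to partite instances with the following properties. Satisfiable formulas give satisfiable instances, and unsatisfiable formulas give instances in which every assignment has value in $[\rho-\tau,\rho+\tau]$. Call $P$ **fully resistant** if it is $\tau$-hard for every $\tau>0$. This implies all four forms of resistance.

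### Previous results

Resistance is classified for arity three [Hå, Zw] and partly classified for arity four [Ha]. Pairwise independence gives general sufficient conditions [AM, Ch]. The best general results were proved under the Unique Games Conjecture (UGC).

- Raghavendra [Ra] showed that a basic semidefinite program (SDP) determines the approximation threshold. Raghavendra and Steurer [RS] compute that threshold to any prescribed accuracy. Hence the approximable predicates are recursively enumerable.
- Austrin and Khot [AK] characterized partite resistance for even predicates and raised the question of decidability. They considered the least advantage $\varepsilon_k$ over $\rho$ among approximable $k$-ary predicates. They called it "possible (though seemingly unlikely)" that $\varepsilon_k$ tends to zero faster than any computable function.
- Khot, Tulsiani and Worah [KTW] characterized strong resistance by the existence of a *vanishing measure*, and partite resistance by a termwise version of that condition. Both are defined in Section 2. They asked whether their criterion is decidable, and whether measures with boundedly many support points suffice.

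Potechin [Po] also records decidability as open. A proof of the UGC was announced in 2026 [OAI]. It removes the hypothesis from these characterizations but does not address their decidability, and we do not use it. To my knowledge, no undecidability result was known for any of these notions.

### New results

**Theorem 1.** There is an algorithm that, given a program $e$, outputs a Boolean predicate $P_e$ such that:

1. If $e$ runs forever, then $P_e$ is fully resistant and has a termwise vanishing measure.
2. If $e$ halts, then $P_e$ is approximable and has no vanishing measure.

Consequently, both criteria of [KTW] are undecidable. If P ≠ NP, each of the four forms of approximation resistance is undecidable.

The assumption P ≠ NP is necessary, since otherwise every nonconstant predicate is trivially resistant.

**Theorem 2.** For every computable $g:\mathbb N\to\mathbb N_{>0}$ and all sufficiently large $k$, some approximable $k$-ary predicate is $1/g(k)$-hard.

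So if P ≠ NP, the advantage $\varepsilon_k$ does tend to zero faster than any computable function.

**Theorem 3.** Some fully resistant predicate has a vanishing measure, but none of its vanishing measures has an atom.

Section 7 adds an explicit predicate of arity 12 that separates resistance from strong resistance.

### Method

Brakensiek, Huang, Potechin and Zwick [BHPZ] bound all rounding schemes for MAX NAE-SAT at once. They expand a scheme's performance into *moment functions*. They remove unwanted moments by making one vector orthogonal to the others. They then mix clauses of different sizes, so that moments of different orders constrain one another. (The same authors have since ruled out a $7/8$-approximation for MAX SAT under the UGC [BHPZ2].)

We run this method backwards, choosing the moment constraints first and then building a predicate that imposes them. Moments of order two confine a hard SDP solution to a prescribed set of assignments. Moments of order three force certain biases to be zero, which confines the remaining biases to an arbitrary rational polytope. Each higher odd order imposes one equation on the distribution of those biases. Together these equations say that a given piecewise affine dynamical system has an invariant measure. Orthogonality removes every other Fourier term.

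Theorems 1–3 rely on two substantial external results, both stated below: the hardness of smooth Label Cover and Hooper's theorem.

## 2. Moment functions

Write $P=\sum_T\hat P(T)x_T$, where $x_T=\prod_{i\in T}x_i$. Let $\Delta(P)$ be the simplex of distributions on $P^{-1}(1)$.

A distribution $\mu$ on $\{\pm1\}^k$ has *biases* $b_i=\mathbb E_\mu x_i$ and second moments $b_{ij}=\mathbb E_\mu x_ix_j$. Let $G$ be the Gaussian vector with the same first and second moments. A *rounding function* is a continuous $f:[-1,1]\times\mathbb R\to[-1,1]$ with $f(-b,-g)=-f(b,g)$. Its moment functions and its advantage are

$$F_T[f](\mu)=\mathbb E\prod_{i\in T}f(b_i,G_i),\qquad A_f(\mu)=\sum_{T\ne\emptyset}\hat P(T)\,F_T[f](\mu).$$

These are continuous in $\mu$. Call a probability measure $\Lambda$ on $\Delta(P)$ **blocking** if $\int A_f\,d\Lambda\le0$ for every rounding function $f$.

The next lemma is the usual duality argument; compare [AK, KTW].

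**Lemma 4.** If $P$ has no blocking measure, then $P$ is approximable.

*Proof.* Suppose no finite convex combination of the functions $A_f$ is strictly positive on $\Delta(P)$. Separate their convex hull from the open cone of strictly positive continuous functions. The Hahn–Banach and Riesz theorems then give a blocking measure.

So some finite convex combination $A=\sum_jp_jA_{f_j}$ satisfies $A\ge2\gamma>0$ on $\Delta(P)$. By compactness, $A(\mu)\ge\gamma$ whenever $\mu(P=0)$ is small enough. Since $A$ is bounded, there is a constant $C$ such that

$$A(\mu)\ge\gamma-C\,\mu(P=0)\quad\text{for every distribution }\mu\text{ on }\{\pm1\}^k.$$

The basic SDP has a unit vector $\mathbf v_0$ and a unit vector $\mathbf v_x$ for each literal, with $\mathbf v_{-x}=-\mathbf v_x$. For each constraint, with literals $x_1,\dots,x_k$, it has a distribution $\mu$ satisfying $b_i=\mathbf v_0\cdot\mathbf v_{x_i}$ and $b_{ij}=\mathbf v_{x_i}\cdot\mathbf v_{x_j}$. It maximizes the average of $\mu(P=1)$, and its value is at least the true optimum.

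Given a solution, choose $j$ with probability $p_j$ and choose a standard Gaussian vector $\mathbf r$. Put

$$b_x=\mathbf v_0\cdot\mathbf v_x,\qquad G_x=b_x+\mathbf r\cdot(\mathbf v_x-b_x\mathbf v_0).$$

Set the variables independently, giving $x$ mean $f_j(b_x,G_x)$. Since $f_j$ is odd, the same formula holds for negated literals. A constraint with local distribution $\mu$ is therefore satisfied with probability $\rho+A(\mu)$.

Thus SDP value at least $1-2\varepsilon$ implies optimum at least $\rho+\gamma-2C\varepsilon$. For small $\varepsilon$ this exceeds $\rho+\varepsilon$, so approximating the SDP value solves the gap problem. ∎

We now recall the criteria of [KTW]. Let $I=(i_1,\dots,i_t)$ be a tuple of distinct indices and let $z\in\{\pm1\}^t$. For $\mu\sim\Lambda$, let $\Lambda_{I,z}$ be the law of the vector of first and second moments of $(z_1x_{i_1},\dots,z_tx_{i_t})$ under $\mu$. Define the signed measure

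$$\Lambda^I=\sum_z z_1\cdots z_t\,\Lambda_{I,z}.$$

The measure $\Lambda$ is **vanishing** if $\sum_{|I|=t}\hat P(I)\Lambda^I=0$ for each $t\ge1$. It is **termwise vanishing** if every summand is zero. In [KTW] the measure lives on the polytope of moments. That polytope is a linear image of $\Delta(P)$ and every probability measure on it lifts, so the formulations are equivalent.

A moment function changes sign when one of its variables is negated. Integrating it against $\Lambda^I$ therefore gives $2^t\int F_I[f]\,d\Lambda$. So a vanishing measure has $\int A_f\,d\Lambda=0$ for all $f$. In particular, **every vanishing measure is blocking**.

## 3. Building the predicate

A **bias system** consists of a nonempty rational polytope $K\subseteq[-1,1]^n$ and a nonempty family $\mathcal T$ of subsets of $[n]$. The sizes of the sets must be odd, pairwise distinct and at least 5. Fix a bias system for Sections 3 and 4.

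Write
$$K=\{b\in[-1,1]^n:\ \ell(b)\ge0\text{ for all }\ell\in\mathcal L\},$$
where $\mathcal L$ is a finite set of affine functions. Scale them so that all coefficients, including the constant terms, are even integers. For each $\ell$ choose a positive even integer $m_\ell\ge\max_{y\in\{\pm1\}^n}|\ell(y)|$.

The predicate has *data variables* $y_1,\dots,y_n$ and triples of variables $(w_j,w_j',w_j'')$ for $j\in J$. We call $w_j'$ and $w_j''$ *shares*. The index set $J$ is the disjoint union of:

- a *guard set* $J_g$ of size 12;
- a *slack set* $J_\ell$ of size $m_\ell$ for each $\ell\in\mathcal L$;
- *coin sets* $C_1,\dots,C_h$, each of size $n$, where $h$ is chosen below.

Let $J_0=J_g\cup\bigcup_\ell J_\ell$. The *core* consists of $y$ and the triples indexed by $J_0$. Define

$$q=\sum_{j\in J_g}w_j'w_j'',\qquad R=\sum_{j\in J_0}w_jw_j'w_j''+\sum_{T\in\mathcal T}y_T.$$

Let $S$ be the set of core assignments that satisfy $w_jw_j'w_j''=1$ for all $j\in J_0$, together with

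$$\sum_{j\in J_g}w_j=0,\qquad \sum_{j\in J_\ell}w_j\le\ell(y)\quad(\ell\in\mathcal L).\tag{1}$$

Note that $q=0$ on $S$.

**Lemma 5.** One can compute $h$ and a predicate $P$ with the following properties.

- **(P1)** If $P=1$, then $q\ge0$. If also $q=0$, then the core lies in $S$.
- **(P2)** If the core lies in $S$ and every coin triple has product 1, then $P=1$.
- **(P3)** If $q\ge10$, then $P=1$.
- **(P4)** $P=\rho+\alpha q+\beta R+\mathcal E$ with $\alpha>0$ and $0<\beta\le1$. Every monomial of $\mathcal E$ contains at least four guard shares, or all $3n$ variables of some coin set.

*Proof.* Let $u\in\{\pm1\}^{24}$ denote the guard shares, and let $\xi$ denote the rest of the core. Put $t_j=w_j'w_j''$ for $j\in J_g$. Let $U=\{u:0<q<10\}$. This is the set where between two and five of the $t_j$ equal $-1$.

*Interpolation.* We claim that a multilinear polynomial in $u$ of degree at most 3 that vanishes on $U$ is zero. Recall that a multilinear polynomial of degree at most 3 that vanishes on a Hamming ball of radius 3 is zero. To see this, use $0/1$ coordinates with origin at the centre and induct on the size of a monomial.

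Fix all the $w_j'$. The polynomial becomes one of degree at most 3 in $t$. Fix any two of the $t_j$ to $-1$. The restriction vanishes on a ball of radius 3, so it is zero. Hence the polynomial vanishes whenever at least two $t_j$ equal $-1$. That region contains a ball of radius 3, which proves the claim.

The characters of degree at most 3 are thus linearly independent on $U$. So any rational values for the Fourier coefficients of degree at most 3 are attained by a rational function supported on $U$.

For each $\xi$, compute such a function $H(\cdot,\xi)$ whose coefficients of degree at most 3 agree with those of $R(\cdot,\xi)-\mathbf 1_S(\cdot,\xi)$. Since $R$ has degree 2 in $u$,

$$H+\mathbf 1_S=R+(\text{monomials with at least four guard shares}).\tag{2}$$

*A nonnegative integer function.* Choose a positive integer $D$ such that $DH$ is integer-valued. Choose $M=2^{h-1}\ge D\max(1,\|H\|_\infty)$, and put

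$$Q=M\big(\mathbf 1[q>0]+\mathbf 1[q\ge10]\big)+D(H+\mathbf 1_S).$$

Then $Q$ takes values in $\{0,\dots,2^h\}$. It equals $0$ when $q<0$, equals $D\mathbf 1_S$ when $q=0$, and equals $2^h$ when $q\ge10$.

The function $\mathbf 1[q>0]+\mathbf 1[q\ge10]$ is symmetric, increasing and nonconstant in $t$. Its expansion therefore consists of a constant, a positive multiple of $q$, and monomials with at least four guard shares.

*A Boolean function.* Let $c_i$ be the product of all $3n$ variables of the coin set $C_i$. Fix a bijection $\operatorname{num}:\{\pm1\}^h\to\{0,\dots,2^h-1\}$ with $\operatorname{num}(1,\dots,1)=0$. Define

$$P=\mathbf 1[\operatorname{num}(c_1,\dots,c_h)<Q].$$

Properties (P1)–(P3) follow from the values of $Q$. The average of $P$ over the coin variables is $Q/2^h$, and every other monomial of $P$ contains some $c_i$. With (2), this gives (P4) with $\beta=D/2^h$. ∎

**Lemma 6.** Let $\Lambda$ be a blocking measure for this $P$. Draw $\mu\sim\Lambda$ and let $b=(\mathbb E_\mu y_i)_{i\le n}$. Then $b\in K$ almost surely, and

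$$\mathbb E\prod_{i\in T}\psi(b_i)=0\tag{3}$$

for every $T\in\mathcal T$ and every continuous odd $\psi:[-1,1]\to\mathbb R$.

*Proof.* Let $f_\lambda(b,g)$ be $\lambda g$ truncated to $[-1,1]$. Each $G_i$ has second moment 1, so Gaussian tail bounds show that truncation changes each moment by $O(\lambda^4)$, uniformly in $\mu$. By (P4), as $\lambda\downarrow0$,

$$A_{f_\lambda}(\mu)=\alpha\lambda^2\,\mathbb E_\mu q+\beta\lambda^3\sum_{j\in J_0}\mathbb E\big[G_{w_j}G_{w_j'}G_{w_j''}\big]+O(\lambda^4).\tag{4}$$

*Order two.* Since $\Lambda$ is blocking, $\int\mathbb E_\mu q\,d\Lambda\le0$. By (P1), almost every $\mu$ has $q=0$ and core in $S$ throughout its support. So the first term of (4) is zero almost surely.

*Order three.* Fix such a $\mu$ and a triple in $J_0$, with biases $a_1,a_2,a_3$. The triple has product 1, so the expected product of any two of its variables is the bias of the third. The formula for a Gaussian third moment gives

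$$\begin{aligned}\mathbb E\big[G_{w_j}G_{w_j'}G_{w_j''}\big]&=a_1a_2a_3+a_1(a_1-a_2a_3)+a_2(a_2-a_1a_3)+a_3(a_3-a_1a_2)\\&=a_1^2+a_2^2+a_3^2-2a_1a_2a_3\\&\ge\tfrac13(a_1^2+a_2^2+a_3^2).\end{aligned}$$

The last step uses $|a_1a_2a_3|\le|a_1a_2a_3|^{2/3}\le\frac13\sum_i a_i^2$.

The integral of the $\lambda^3$ coefficient in (4) must be nonpositive. Hence, almost surely, every variable of every triple in $J_0$ has bias zero. Taking expectations in (1) gives $\ell(b)\ge0$ for all $\ell$. So $b\in K$.

*Higher orders.* Now use the rounding function $f(b,g)=\lambda\psi(b)$, with $\lambda$ small and of either sign. Since $\psi(0)=0$, every monomial containing a variable from a triple in $J_0$ contributes zero. By (P4),

$$0\ge\int A_f\,d\Lambda=\beta\sum_{T\in\mathcal T}\lambda^{|T|}\,\mathbb E\prod_{i\in T}\psi(b_i)+O(|\lambda|^{3n}).$$

The exponents $|T|$ are distinct, odd and at most $n$. If some coefficient were nonzero, the lowest such term would make the right side positive for a small $\lambda$ of suitable sign. This proves (3). ∎

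## 4. Hardness

We now prove a converse to Lemma 6. Consider a finite list of rational points of $K$. For each $T\in\mathcal T$, delete a fraction $\tau_T$ of the entries so that the rest split into:

- single points having a zero coordinate in $T$; and
- pairs of points that agree on $T$, except that one coordinate is negated.

If this is possible with $\sum_T\tau_T\le\tau$, we say that the list has **defect at most $\tau$**.

Each such single point or pair contributes zero to a sum of products of odd functions. So for $b$ uniform on the list and any odd functions $\psi_i:[-1,1]\to[-1,1]$,

$$\Big|\mathbb E_b\prod_{i\in T}\psi_i(b_i)\Big|\le\tau_T.\tag{5}$$

**Lemma 7.** For each rational $b\in K$ there is a rational distribution $\nu_b$ of $(y,(w_j)_{j\in J})$ such that the $y_i$ are independent with means $b_i$, every $w_j$ has mean zero, and (1) always holds.

*Proof.* Sample $y$ as required. Choose the guard $w_j$ uniformly subject to having sum zero, and choose the coin $w_j$ uniformly.

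For each $\ell$, use fresh randomness to set $Z=\ell(y)$ with probability $m_\ell/(m_\ell+\ell(b))$, and $Z=-m_\ell$ otherwise. This is a valid probability because $\ell(b)\ge0$. Then $\mathbb EZ=0$ and $Z\le\ell(y)$, and $Z$ is an even integer in $[-m_\ell,m_\ell]$. Choose $(w_j)_{j\in J_\ell}$ uniformly subject to having sum $Z$. By symmetry, each of these variables has mean zero. ∎

**Lemma 8.** If there are lists of arbitrarily small defect, then $P$ has a termwise vanishing measure.

*Proof.* Extend $\nu_b$ to a distribution $\mu_b$ by choosing the $w_j'$ independently and uniformly and setting $w_j''=w_jw_j'$. By (P2), $\mu_b\in\Delta(P)$. Every share has mean zero and is orthogonal to every other variable. For the two shares of one triple, this holds because $\mathbb Ew_j=0$. So negating a share changes no first or second moment.

Let $\Lambda$ be the law of $\mu_b$, with $b$ uniform on a list of defect at most $\tau$. Then $\Lambda^I=0$ whenever $I$ contains a share.

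By (P4), the only nonconstant monomials without a share are the $y_T$ with $T\in\mathcal T$. The moments of the data variables are $b_i$ and $b_ib_j$ for $i\ne j$. So if $I$ enumerates $T$, the single points and pairs contribute zero to $\Lambda^I$. Hence $\Lambda^I$ has total variation at most $2^n\tau$.

Let $\tau\to0$ and take a weak limit point of these measures. The maps $\Lambda\mapsto\Lambda^I$ are weakly continuous, so the limit is termwise vanishing. ∎

For NP-hardness we use the following theorem of Khot [Kh]; see also [FGRW, Theorem D.2].

**Smooth Label Cover.** For every $\delta>0$ there are finite alphabets $\Sigma,\Sigma'$ and a polynomial-time reduction from 3SAT with the following output. It produces a bipartite graph, a distribution on its edges $(v,v')$, and maps $\pi_{vv'}:\Sigma'\to\Sigma$. Left vertices $v$ take labels in $\Sigma$, and right vertices $v'$ take labels in $\Sigma'$. An edge is satisfied if $\pi_{vv'}$ sends the label of $v'$ to the label of $v$.

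- If the formula is satisfiable, some labeling satisfies all edges.
- Otherwise, every labeling satisfies edges of total weight at most $\delta$.
- For every $v'$ and distinct $r_1,r_2\in\Sigma'$, we have $\Pr_{v\mid v'}[\pi_{vv'}(r_1)=\pi_{vv'}(r_2)]\le\delta$.

**Lemma 9.** If there is a list of defect at most $\tau$, then $P$ is $(\tau+\varepsilon)$-hard for every $\varepsilon>0$.

*Proof.* We run a version of Håstad's three-query test [Hå] on each triple. As in the perfect-completeness tests of [Hå, HK], the noise is directed into accepting assignments. Here those assignments come from (P3).

Fix a small rational $\eta>0$ with $\kappa:=|J|\eta<1$, and take a smooth Label Cover instance with parameter $\delta$.

**Variables.** Each left vertex $v$ has tables $Y_{i,v},W_{j,v}:\{\pm1\}^\Sigma\to\{\pm1\}$, for $i\le n$ and $j\in J$. Each right vertex $v'$ has tables $W'_{j,v'},W''_{j,v'}:\{\pm1\}^{\Sigma'}\to\{\pm1\}$. Entries at opposite points are opposite literals of one variable, so every table is odd. Each argument position of $P$ has its own tables, so the instance is partite.

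**Constraints.** A constraint is sampled as follows.

1. Choose $b$ uniformly from the list. Independently choose the left endpoint $v$ of a random edge.
2. Independently for each $r\in\Sigma$, draw $(y(r),w(r))\sim\nu_b$. Also draw an independent $\iota(r)\in J\cup\{*\}$, equal to each $j\in J$ with probability $\eta$. Put
$$a_j(r)=\begin{cases}w_j(r)&\text{if }\iota(r)=*,\\0&\text{if }\iota(r)=j,\\1&\text{otherwise.}\end{cases}$$
3. Independently for each $j\in J$, choose an edge $(v,v_j)$ conditioned on $v$, and choose strings $w_j',w_j''\in\{\pm1\}^{\Sigma'}$ as follows. The pairs $(w_j'(r'),w_j''(r'))$ are independent over $r'\in\Sigma'$. If $a_j(\pi_{vv_j}(r'))\ne0$, the pair is uniform subject to having that product. Otherwise it is uniform on $\{\pm1\}^2$.
4. Apply $P$ to the entries $Y_{i,v}(y_i)$, $W_{j,v}(w_j)$, $W'_{j,v_j}(w_j')$ and $W''_{j,v_j}(w_j'')$.

All parameters are constants, so this distribution can be listed in polynomial time.

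**Completeness.** Given a perfect labeling, let each table output the coordinate indexed by its vertex's label. Let $r$ be the label of $v$. The two shares of triple $j$ then have product $a_j(r)$ whenever $a_j(r)\ne0$.

If $\iota(r)=*$, the constraint holds by Lemma 7 and (P2). Otherwise at least eleven of the twelve guard products equal 1. Then $q\ge10$, and the constraint holds by (P3). So every constraint is satisfied.

**Soundness.** Suppose every labeling satisfies weight at most $\delta$, and fix any tables. We bound the expectation of each nonconstant monomial of $P$.

First consider $y_T$ with $T\in\mathcal T$. Given $b$ and $v$, the strings $y_i$ are independent. The mean of $Y_{i,v}(y_i)$ is an odd function of $b_i$. By (5), the expectation of this monomial has absolute value at most $\tau_T$.

Every other nonconstant monomial contains a share, say from triple $j$. Condition on steps 1 and 2. The choices for different triples in step 3 are then independent. So the monomial's expectation has absolute value at most $\mathbb E|\Phi|$, where $\Phi$ is the conditional expectation of the product of its shares from triple $j$.

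If it contains only one of these shares, then $\Phi=0$, because the queried string is uniform and the table is odd. If it contains both, Fourier expansion gives

$$\Phi=\mathbb E_{v'\mid v}\sum_{B\subseteq\Sigma'}\gamma_{v'}(B)\prod_{r'\in B}a_j(\pi_{vv'}(r')),\qquad \gamma_{v'}(B)=\widehat{W'_{j,v'}}(B)\,\widehat{W''_{j,v'}}(B).$$

Only sets $B$ of odd size occur, and $\sum_B|\gamma_{v'}(B)|\le1$ by Cauchy–Schwarz. The variables $a_j(r)$, for $r\in\Sigma$, are independent of each other and of $(b,v)$, since their law given $b$ does not depend on $b$. Each is zero with probability $\eta$ and has mean $\kappa-\eta$.

Fix an integer $t$. Write $\Phi=\Phi_{\ge}+\Phi_{<}$, according to whether $|B|\ge t$ or $|B|<t$.

*Large sets.* Fix $v'$ and $B$ with $|B|\ge t$. By smoothness, $|\pi_{vv'}(B)|\ge t$ except with probability at most $t^2\delta$. When this holds, the product over $B$ is nonzero with probability at most $(1-\eta)^t$. Therefore

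$$\mathbb E|\Phi_\ge|\le(1-\eta)^t+t^2\delta.$$

*Small sets.* Expand $\mathbb E\,\Phi_<^2$ using two independent neighbors $v',v''$ of $v$ and two sets $B',B''$.

Suppose $\pi_{vv'}(B')$ and $\pi_{vv''}(B'')$ are disjoint. The two products are then independent. Since the sets have odd size, each product contains some $a_j(r)$ to an odd power, so its mean has absolute value at most $\kappa$. All such terms together contribute at most $\kappa^2$.

The other terms contribute at most

$$\omega=\mathbb E_{v,v',v''}\sum_{|B'|,|B''|<t}|\gamma_{v'}(B')|\,|\gamma_{v''}(B'')|\;\mathbf 1\big[\pi_{vv'}(B')\cap\pi_{vv''}(B'')\ne\emptyset\big].$$

To bound $\omega$, define a random labeling. A right vertex $v'$ picks a set $B$ of size less than $t$ with probability $|\gamma_{v'}(B)|$, and then picks a uniform element of $B$. With the leftover probability it picks an arbitrary label. A left vertex picks a random neighbor, runs an independent copy of that neighbor's procedure, and projects the result. This labeling satisfies expected weight at least $\omega/t^2$. Hence $\omega\le t^2\delta$.

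Combining the two bounds,

$$\mathbb E|\Phi|\le(1-\eta)^t+t^2\delta+\sqrt{\kappa^2+t^2\delta}.$$

Choose $\eta$ small, then $t$ large, then $\delta$ small, so that this is at most $2^{-k}\varepsilon$. There are at most $2^k$ monomials, and each coefficient has absolute value at most 1. So every assignment has value within $\tau+\varepsilon$ of $\rho$. ∎

## 5. Encoding a dynamical system

A **polyhedral relation** is a finite union $\Gamma=\Gamma_1\cup\dots\cup\Gamma_m$ of bounded rational polytopes in $\mathbb R^d\times\mathbb R^d$. A *path* is a sequence $s^0,s^1,\dots$ with $(s^t,s^{t+1})\in\Gamma$ at each step. A probability measure on $\mathbb R^d$ is *stationary* if it equals both marginals of some probability measure on $\Gamma$.

We associate a bias system with $\Gamma$. After a rational affine rescaling of each coordinate, assume that $\Gamma\subseteq X\times X$. Here $X=X_1\times\dots\times X_d$, and the $X_i$ are pairwise disjoint closed rational intervals in $(0,1)$. Put

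$$Z_0=\{(1,s,s):s\in X\},\qquad Z_j=\{(-1,s,s'):(s,s')\in\Gamma_j\}\quad(1\le j\le m).$$

Let $\mathbf e_0,\dots,\mathbf e_m$ be the standard basis of $\mathbb R^{m+1}$. The *lift* of a point $\zeta\in Z_j$ is

$$(\zeta,\ \mathbf e_j,\ \mathbf 1-\mathbf e_j,\ 1,\dots,1).$$

Let $K$ be the convex hull of all lifts. Name its coordinates $(\sigma,s,s',p,\bar p)$, followed by the padding coordinates, which equal 1. Let $\mathcal T$ consist of the coordinate sets

$$\{p_j,\bar p_j\}\ \ (0\le j\le m),\qquad\{\sigma,s_1,\dots,s_d\},\qquad\{\sigma,s_1',\dots,s_d'\}.$$

Enlarge these sets with padding coordinates so that their sizes are distinct, odd and at least 5. Let $P_\Gamma$ be the predicate that Lemma 5 gives for $(K,\mathcal T)$. It is computable from $\Gamma$.

**Proposition 10.**

(a) If $\Gamma$ has a path with $N$ steps, then $P_\Gamma$ is $(2/N)$-hard. If $\Gamma$ has an infinite path, then $P_\Gamma$ is fully resistant and has a termwise vanishing measure.

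(b) Under any blocking measure for $P_\Gamma$, the law of the vector of biases $s$ is stationary for $\Gamma$.

(c) If $\Gamma$ has no infinite path, then $P_\Gamma$ is approximable and has no vanishing measure.

*Proof.* (a) Fix the piece $\Gamma_j$ used at each step of the path. The paths using these pieces form a nonempty rational polytope, so we may take $s^0,\dots,s^N$ rational. List the lifts of the $2N$ points

$$(1,s^t,s^t),\qquad(-1,s^t,s^{t+1})\qquad(0\le t<N).$$

Every entry has a zero coordinate in each set $\{p_j,\bar p_j\}$. For the set containing $\sigma$ and $s$, pair the two entries with the same $t$. For the set containing $\sigma$ and $s'$, pair $(-1,s^t,s^{t+1})$ with $(1,s^{t+1},s^{t+1})$, which leaves two entries unpaired. The defect is thus at most $1/N$. Apply Lemmas 8 and 9.

(b) We apply Lemma 6. Taking $\psi(x)=x$ gives $\mathbb E[p_j(1-p_j)]=0$ for all $j$. Since $p$ is a probability vector, it is almost surely some $\mathbf e_j$. Then $(\sigma,s,s')\in Z_j$, because $Z_j$ is convex. So almost surely either $\sigma=1$ and $s=s'$, or $\sigma=-1$ and $(s,s')\in\Gamma$.

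Let $\phi_i:X_i\to\mathbb R$ be any continuous functions. The intervals are disjoint and lie in $(0,1)$, so the $\phi_i$ have a common continuous odd extension $\psi$ with $\psi(1)=1$. For $\phi(s)=\prod_i\phi_i(s_i)$, equation (3) gives

$$\mathbb E[\sigma\,\phi(s)]=\mathbb E[\sigma\,\phi(s')]=0.$$

By Stone–Weierstrass, this holds for all continuous $\phi$ on $X$. Taking $\phi=1$ shows that $\sigma$ is a uniform sign. It follows that

$$\operatorname{Law}(s\mid\sigma=-1)=\operatorname{Law}(s\mid\sigma=1)=\operatorname{Law}(s'\mid\sigma=1)=\operatorname{Law}(s'\mid\sigma=-1).$$

This common law is the law of $s$. It equals both marginals of $\operatorname{Law}((s,s')\mid\sigma=-1)$, which is a measure on $\Gamma$.

(c) Suppose a blocking measure exists. By (b), some probability measure on $\Gamma$ has equal marginals. Its support is compact, so both projections of the support equal the support of the common marginal. Every point of this nonempty set therefore has a successor in the set, which gives an infinite path.

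So if there is no infinite path, there is no blocking measure and hence no vanishing measure. Lemma 4 shows that $P_\Gamma$ is approximable. ∎

## 6. Proofs of the theorems

**Hooper's theorem** ([Ho]; see also [KO]). From a program $e$ one can compute a deterministic one-tape Turing machine $\mathcal M_e$ such that $e$ runs forever if and only if $\mathcal M_e$ has an infinite run from some configuration. The configuration may have any state and any bi-infinite tape contents.

**Proof of Theorem 1.** We use the standard piecewise affine encoding of a Turing machine [Mo, BBKPT].

Number the states of $\mathcal M_e$, and let its tape symbols be $0,\dots,a-1$. The maps $\varphi_c(x)=(2c+x)/(2a)$ send $[0,1]$ to pairwise disjoint subintervals of $[0,1]$. A point $(z,c,l,r)\in\mathbb R^4$ will represent the state, the scanned symbol and the two halves of the tape.

Suppose that in state $z$, reading $c$, the machine writes $\tilde c$, enters state $z'$ and moves right. For each symbol $c'$, include in $\Gamma_e$ the polytope

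$$\Big\{\big((z,c,l,\varphi_{c'}(r)),\ (z',c',\varphi_{\tilde c}(l),r)\big):\ l,r\in[0,1]\Big\}.$$

Left moves are symmetric. An instruction without a move gives the pairs $((z,c,l,r),(z',\tilde c,l,r))$.

Encode a half-tape $c_1c_2\cdots$ as $\sum_i2c_i(2a)^{-i}$. This turns an infinite run into an infinite path.

Conversely, decode each $x\in[0,1]$ as an infinite word $\operatorname{word}(x)$. Set $\operatorname{word}(\varphi_c(x))=c\operatorname{word}(x)$, and set $\operatorname{word}(x)=000\cdots$ if $x$ lies in none of the images. The images are disjoint, so this determines every letter. Each step of $\Gamma_e$ decodes to a step of the machine. So an infinite path gives an infinite run.

Thus $\Gamma_e$ has an infinite path exactly when $e$ runs forever. Put $P_e=P_{\Gamma_e}$. Items 1 and 2 follow from Proposition 10.

Deciding either criterion of [KTW] would therefore decide the halting problem. If P ≠ NP, an approximable predicate has none of the four forms of resistance. So deciding any of those would also decide the halting problem. ∎

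**Proof of Theorem 2.** We may assume that $g$ is nondecreasing. Whether a polyhedral relation has a path with a given number of steps is decidable, by solving finitely many linear programs.

By Kleene's recursion theorem, we can define a computable sequence of programs $e_1,e_2,\dots$ in which each program may refer to the whole sequence. Put

$$k_n=n+\max_{i\le n}\operatorname{arity}(P_{e_i}).$$

Program $e_n$ tests whether $\Gamma_{e_n}$ has a path with $2g(k_{n+1})$ steps. It halts if so, and loops otherwise.

If $e_n$ looped, then $\Gamma_{e_n}$ would have an infinite path, and the test would have succeeded. So $e_n$ halts and the test succeeds. By Proposition 10, $P_{e_n}$ is approximable and $1/g(k_{n+1})$-hard.

For $k_n\le k<k_{n+1}$, add ignored arguments to $P_{e_n}$ until its arity is $k$. The resulting predicate is approximable and $1/g(k)$-hard. ∎

**Proof of Theorem 3.** We use the multipliers from Kari's aperiodic tile set [Ka]. Let

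$$\Gamma=\{(s,2s):1\le s\le\tfrac32\}\ \cup\ \{(s,\tfrac23s):\tfrac32\le s\le3\}.$$

Every point of $[1,3]$ has a successor in $[1,3]$. By Proposition 10(a), $P_\Gamma$ is fully resistant and has a vanishing measure.

Under the map $s\mapsto\log_3s\bmod1$, every step becomes rotation by the irrational number $\log_32$. A probability measure invariant under this rotation has no atoms. Hence no stationary measure has an atom.

By Proposition 10(b), under every vanishing measure the bias $s$ has an atomless law. So the measure has no atoms, whether it is viewed on $\Delta(P)$ or on the polytope of moments. ∎

## 7. Resistance does not imply strong resistance

In [BHPZ], the first-order gain on one clause size is offset by the loss on another, and a negative square remains. The same mechanism gives the following example, which is independent of Sections 3–6.

**Proposition 11.** Some predicate of arity 12 is approximation resistant but has no vanishing measure. If P ≠ NP, it is not strongly resistant.

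*Proof.* The arguments are $x_1,x_2,x_3$ and three further triples, whose products are $c_1,c_2,c_3$. With $\operatorname{num}$ as in Lemma 5, define

$$P=1\iff x_1=1\ \text{ and }\ \operatorname{num}(c_1,c_2,c_3)<1+(1-x_2)(1-x_3).$$

The average of $P$ over uniform $c$ is $\frac1{16}(1+x_1)\big(1+(1-x_2)(1-x_3)\big)$. So $\rho=1/8$.

Håstad [Hå] proved that, for systems of equations saying that a product of three literals is 1, it is NP-hard to distinguish optimum at least $1-\varepsilon$ from optimum at most $\frac12+\varepsilon$. In the second case every assignment has value within $\varepsilon$ of $\frac12$, because negating the assignment flips every equation.

Take three disjoint copies of such a system and a pool of $m$ new variables. A constraint takes $x_1,x_2,x_3$ to be random distinct pool variables. It takes its three triples from independent random equations, one in each copy.

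In the YES case, setting the whole pool to 1 gives value at least $1-3\varepsilon$. In the NO case, consider any assignment, and let $t$ be its mean on the pool. Up to an error $O(\varepsilon+1/m)$, its value is

$$\frac{(1+t)\big(1+(1-t)^2\big)}{16}=\frac18-\frac{t^2(1-t)}{16}\le\frac18.$$

So $P$ is approximation resistant.

On $\Delta(P)$ we always have $b_1=1$. The rounding function $f(b,g)=-b$ therefore has $A_f=-1/8$ everywhere on $\Delta(P)$. So no measure is vanishing.

Finally, majority vote maximizes the weight of constraints whose first literal is true. If that weight is below $1-\varepsilon$, then so is the optimum. Otherwise the negation of the majority assignment has value at most $\varepsilon$. For $\varepsilon<1/16$, this solves the strong gap problem in polynomial time. ∎

The arXiv version of [KTW] states the vanishing-measure criterion for ordinary resistance as well. Proposition 11 shows that it must be read as a criterion for strong resistance, as in the proceedings version and in [Po].

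## References

- **[AK]** P. Austrin, S. Khot. A characterization of approximation resistance for even $k$-partite CSPs. ITCS 2013. arXiv:1301.2731.
- **[AM]** P. Austrin, E. Mossel. Approximation resistant predicates from pairwise independence. *Computational Complexity* 18, 2009.
- **[BBKPT]** V. Blondel, O. Bournez, P. Koiran, C. Papadimitriou, J. Tsitsiklis. Deciding stability and mortality of piecewise affine dynamical systems. *Theoretical Computer Science* 255, 2001.
- **[BHPZ]** J. Brakensiek, N. Huang, A. Potechin, U. Zwick. On the mysteries of MAX NAE-SAT. SODA 2021. arXiv:2009.10677.
- **[BHPZ2]** J. Brakensiek, N. Huang, A. Potechin, U. Zwick. No polynomial-time 7/8-approximation algorithm for MAX SAT, assuming UGC and P ≠ NP. arXiv:2611.38240.
- **[Ch]** S. O. Chan. Approximation resistance from pairwise-independent subgroups. *J. ACM* 63, 2016.
- **[FGRW]** V. Feldman, V. Guruswami, P. Raghavendra, Y. Wu. Agnostic learning of monomials by halfspaces is hard. arXiv:1012.0729.
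- **[Ha]** G. Hast. *Beating a Random Assignment*. PhD thesis, KTH, 2005.
- **[Hå]** J. Håstad. Some optimal inapproximability results. *J. ACM* 48, 2001.
- **[HK]** J. Håstad, S. Khot. Query efficient PCPs with perfect completeness. *Theory of Computing* 1, 2005.
- **[Ho]** P. K. Hooper. The undecidability of the Turing machine immortality problem. *J. Symbolic Logic* 31, 1966.
- **[Ka]** J. Kari. A small aperiodic set of Wang tiles. *Discrete Mathematics* 160, 1996.
- **[Kh]** S. Khot. Hardness results for coloring 3-colorable 3-uniform hypergraphs. FOCS 2002.
- **[KO]** J. Kari, N. Ollinger. Periodicity and immortality in reversible computing. MFCS 2008.
- **[KTW]** S. Khot, M. Tulsiani, P. Worah. A characterization of strong approximation resistance. STOC 2014. See also arXiv:1305.5500.
- **[Mo]** C. Moore. Unpredictability and undecidability in dynamical systems. *Physical Review Letters* 64, 1990.
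- **[OAI]** OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 2026.
- **[Po]** A. Potechin. On the approximation resistance of balanced linear threshold functions. STOC 2019. arXiv:1807.04421.
- **[Ra]** P. Raghavendra. Optimal algorithms and inapproximability results for every CSP? STOC 2008.
- **[RS]** P. Raghavendra, D. Steurer. How to round any CSP. FOCS 2009.
- **[Zw]** U. Zwick. Approximation algorithms for constraint satisfaction problems involving at most three variables per constraint. SODA 1998.
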